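\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\st}{st}

\title{Pseudofinite $\omega$-categorical multilinear structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a countably infinite vector space over $\F_p$ with finitely many multilinear operations and forms. We show that if $V$ is $\omega$-categorical and pseudofinite, then all of them are built from definable linear maps, linear forms and bilinear forms. For odd $p$ we classify these structures. There are countably many, and each is interpretable in the infinite-dimensional orthogonal space. The case of one bilinear map gives the conjecture of D.~Macpherson and K.~Tent on $\omega$-categorical pseudofinite groups.
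\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime. A \emph{multilinear structure} is an $\F_p$-vector space $V$ with finitely many multilinear maps $V^d\to V$ and $V^d\to\F_p$. Associative algebras, Lie algebras and spaces with a trilinear form are examples. Amalgamation produces many $\omega$-categorical structures of this kind. We ask which of them are pseudofinite, that is, infinite models of the theory of finite structures.

If the finite approximations have large automorphism groups, the theory of G.~Cherlin and E.~Hrushovski \cite{CH03} applies, and its basic geometries involve only linear, bilinear and quadratic forms. Without this assumption the question has been answered for particular structures. A.~Chernikov and N.~Hempel \cite{ChH24} showed that the generic alternating forms of arity at least three are not pseudofinite. D.~Macpherson and K.~Tent \cite{MT25} did the same for several generic nilpotent groups (see also \cite{Ell26}). They conjectured that every $\omega$-categorical pseudofinite group is finite-by-abelian-by-finite, and they reduced this to class two, hence to one bilinear map. The analogous statement for $\omega$-categorical groups is known under supersimplicity \cite{EW00} and finite burden \cite{DW20}.

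We answer the question for all arities. In an $\omega$-categorical pseudofinite structure every definable multilinear map is built from linear maps, linear forms and bilinear forms (Theorem \ref{decomp}). For odd $p$ this gives a complete list of the $\omega$-categorical pseudofinite multilinear structures (Theorem \ref{class}). For $p=2$ we prove the decomposition, but we give no list.

The main case is that of a trilinear form. It is a bilinear map into a dual space which need not be interpretable. In Sections 2--4 we work with such duals and bound the dimension of a space of definable linear maps by the largest rank of its elements. We also prove a separation theorem of Hall type for finite spaces of matrices. Together these results make the dual interpretable.

In Section 5 we show that a non-trivial definable bilinear map yields one without zero divisors. In Section 6 we exclude such a map by coding arbitrarily many elements into a tuple of fixed length. Section 7 contains the classification. In the last section we consider groups and rings.

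\section{Definable bilinear maps}

We fix an ultraproduct $\M$ of a sequence of finite structures in a countable language, and assume that $Th(\M)$ is $\omega$-categorical. Definable means definable in $\M^{eq}$ with parameters. We name finitely many parameters whenever it is convenient. Spaces are $\F_p$-spaces, and $K$ is the algebraic closure of $\F_p$.

An internal space has a non-standard integer as its dimension. We use transfer, overspill and $\aleph_1$-saturation for internal sets. We write $a\preceq b$ if $a\le Cb$ for some standard $C$, and $a\ll b$ if $Ca<b$ for all standard $C$. Once an infinite integer $N$ is fixed, $\delta(X)=\st(\log_p|X|/N)$ is the coarse dimension of $X$ \cite{Hru13}.

A bilinear map $F\times X\to Y$ is written as a multiplication. The rank of $f\in F$ is $\dim fX$, and $f^\perp=\ker f$. The same notation is used for $x\in X$. Furthermore $FX$ is the span of the products, and $F^{\fin}$ is the subspace of the elements of finite rank.

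\begin{fact}\label{basic}
$\M$ has the following properties.
\begin{description}
\item[Types] For each $k$ there are finitely many types of $k$-tuples in given sorts. Hence a property that depends only on the type is definable, and the number of elements of a sort that are definable over a $k$-tuple is bounded.
\item[Width] The subgroup generated by a definable set is definable and consists of sums of bounded length. Hence $\dim UV\preceq\dim U+\dim V$ for a definable bilinear map.
\item[Chain] Chains in a uniformly definable family of subgroups have bounded length, since $\M$ does not have the strict order property \cite[Lemma 2.1]{MT25}.
\end{description}
\end{fact}

If $Z$ is definable, we call the annihilators of its definable subspaces the definable subspaces of the internal dual $Z^*$.

\begin{definition}
A bilinear map $F\times X\to Y$ with definable $F$ is \emph{admissible} if it is of one of the following kinds.
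\begin{description}
\item[Map] $X$, $Y$ and the map are definable.
\item[Dual] It is the transpose $F\times W^*\to U^*$ of a definable map $F\times U\to W$.
\item[Form] $X$ is definable, $Y=Z^*$, and the map is given by a definable trilinear form on $F\times X\times Z$.
\end{description}
\end{definition}

This class is closed under transposition, under definable subspaces and quotients, and under forming matrices $F^{b\times a}\times X^a\to Y^b$. Kernels and images of elements of $F$ are definable. So is $\{f:fX'\subseteq Y'\}$ for definable $X'$ and $Y'$.

A tuple $\bar a\in F^k$ gives a \emph{Kronecker module} $M(\bar a)$. It consists of $X$, $Y$ and the $k$ maps $a_i:X\to Y$.

\begin{lemma}\label{baur}
Let $M$ be a finite direct sum of definable spaces and of duals of definable spaces. Consider it as a module over the projections and finitely many further operators. These may be definable linear maps, their transposes, and maps $X\to Z^*$ given by definable bilinear forms. Then $M$ is an internal direct sum of copies of finitely many finite indecomposable modules. Their sizes are bounded in terms of the type of the parameters.
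\end{lemma}

\begin{proof}
No operator leads from a dual space to a definable one. By linear duality, every pp-definable subgroup of a power of $M$ is therefore the direct sum of a definable subgroup and the annihilator of one, over the given parameters. So there are finitely many in each arity, and the module is $\omega$-categorical by pp-elimination \cite{Zie84}.

By a theorem of W.~Baur \cite{Bau75}, a countable $\omega$-categorical module is a direct sum of copies of finitely many finite modules. Hence, for some $s$, every element of $M$ lies in a submodule $E$ of order at most $s$ such that $E^*\otimes E\to E^*\otimes M$ is injective. This condition is first order, and in a finite module it says that $E$ is a direct summand.

Let $B$ be an internal indecomposable summand and choose such an $E$ with $B\cap E\ne0$. The composition of the projections $B\to E\to B$ fixes a non-zero element. By Fitting's lemma it is an automorphism. Hence $|B|\le s$.
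\end{proof}

We call these summands the \emph{blocks} of $M$. For a block $B$ let $d_B$ be the degree of the finite field $\End(B)/\mathrm{rad}$. Then $B\otimes K$ is the sum of $d_B$ different Galois conjugate indecomposable modules. If $B$ has multiplicity $m_B$, then $w(B)=\st(m_Bd_B/N)$ is the \emph{weight} of $B$ and of each of these conjugates. For such a conjugate $C$ we have $w(C)\dim C\le\delta(M)$.

Let $B_0$ be a finite sum of pairwise non-isomorphic finite indecomposable modules. Its $\End(B_0)$-submodules are pp-definable. A simple subquotient belongs to a single summand $B$ and has dimension $d_B$. In a sum of copies of these modules, the corresponding pair of pp-formulas therefore defines a quotient of coarse dimension $w(B)$.

The next lemma combines arguments from \cite{Fla62,FR04,CM22}.

\begin{lemma}\label{fl}
Let $k$ be $\F_p$ or $K$. Let $F$ be a finite $\F_p$-space of maps $X\to Y$ between finite-dimensional $k$-spaces, of average rank $r$. Then $FX'\subseteq Y'$ for some subspaces with $\codim X'+\dim Y'\le4r$.
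\end{lemma}

\begin{proof}
Let $f\in F\otimes K$ have maximal rank $\rho$. Since $K$ is infinite, $F\cdot\ker f\subseteq\im f$. A non-zero $\rho\times\rho$ minor is a polynomial of degree $\rho$ on $F$, and it vanishes at $g$ to order at least $\rho-\operatorname{rank}g$. The average order of vanishing on $F$ is at most $\rho/p$ \cite{DKSS13}. Hence $\rho\le2r$, which settles the case $k=K$. The function $\codim X'+\dim FX'$ is submodular. So its largest minimizer over $K$ is Galois invariant, which settles the case $k=\F_p$.
\end{proof}

\begin{lemma}\label{fin}
For an admissible map $F^{\fin}$ is definable. There are a definable $X'$ of finite codimension and a finite definable $Y_0$ with $F^{\fin}X'\subseteq Y_0$.
\end{lemma}

\begin{proof}
By {\bf Types} the ranks in $F^{\fin}$ are bounded. By Lemma \ref{fl} so are those in $F^{\fin}\otimes K$. Let $f=\sum\gamma_if_i$ have maximal rank there. Take $X'=\bigcap\ker f_i$ and $Y_0=\sum\im f_i$.
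\end{proof}

Passing to $F/F^{\fin}\times X'\to Y/Y_0$ changes ranks by a bounded amount. So we can often assume $F^{\fin}=0$.

\section{Separating tuples}

The following theorem is in the spirit of the covering theorem of J.~Edmonds \cite{Edm65} and the matching theorem of P.~Haxell \cite{Hax95}. The first step of the proof uses the method of G.~Kempf \cite{Kem78}, as in \cite{Der22}. The last step is inspired by M.~Green's work on exterior minors \cite{Gre99}.

\begin{theorem}\label{sep}
Let $F\times X\to Y$ be a bilinear map of finite spaces. Assume
\[\dim X'\le c\,(\codim F'+\dim Y')\quad\text{whenever }F'X'\subseteq Y'.\]
Then there are $\lceil8c\rceil$ elements of $F$ whose kernels have intersection $0$.
\end{theorem}

\begin{proof}
We regard $X$ as a subspace of $F^*\otimes Y$.

\begin{description}
\item[Claim 1] The assumption holds over $K$ with $2c$ in place of $c$.
\end{description}

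Consider decreasing filtrations $\alpha,\beta,\gamma$ of $F_K^*,Y_K,X_K$ with real weights $\ge0$, such that $X_{\ge s}\subseteq\sum_{a+b\ge s}F^*_{\ge a}\otimes Y_{\ge b}$ for all $s$. In adapted bases this says that $\gamma_k\le\alpha_i+\beta_j$ on the support of the tensor. We maximize
\[\textstyle\sum\gamma_k-2c(\sum\alpha_i+\sum\beta_j)-\sum\alpha_i^2-\sum\beta_j^2-\sum\gamma_k^2 .\]
The maximum exists, since there are finitely many supports. Any two filtrations have a common adapted basis, so by strict concavity the maximizer is unique. Hence it is defined over $\F_p$.

A counterexample to the claim gives filtrations with weights $0$ and $s$ that have a positive value for small $s$. Then the maximizer satisfies $\sum\gamma_k>2c(\sum\alpha_i+\sum\beta_j)$. But the assumption gives $\dim X_{\ge2s}\le c(\dim F^*_{\ge s}+\dim Y_{\ge s})$ for all $s>0$. Integration over $s$ yields the opposite inequality.

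\begin{description}
\item[Claim 2] The variety of all $x\in X_K$ of rank at most $r$ has dimension at most $4cr$.
\end{description}

At a general point $x$ of a component, the tangent space $X'$ satisfies $x^\perp X'\subseteq F_Kx$. Apply Claim 1.

\medskip
Replace the map by $F^t\times X\to Y^t$ with $t=\lceil8c\rceil$. This multiplies ranks by $t$. Now the set $Z_j$ of points of rank at most $2j$ in the projective space $P$ of $X_K$ has dimension less than $j$, and $Z_0$ is empty. We have to find one injective element of $F$.

Let $R$ be the symmetric algebra of $F_K^*$ modulo the $p$-th powers of linear forms, and let $A^j=R_j\otimes\Lambda^jY_K$. Every $x\in X_K\subseteq A^1$ has square zero and makes $A^\bullet$ a complex. If $x$ has rank $r$, write $x=\sum_{i\le r}\varphi_i\otimes y_i$. The cohomology of $K[\varphi]/(\varphi^p)\otimes\Lambda(y)$ under multiplication by $\varphi\otimes y$ is spanned by $\varphi^{p-1}$ and $y$. By the K\"unneth formula the cohomology of $R\otimes\Lambda Y_K$ has total degree at least $r$. So $A^\bullet$ is exact at $A^j$ if $r>2j$.

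\begin{description}
\item[Claim 3] If $x_1,\dots,x_n$ is a basis of $X$, then $x_1\cdots x_n\ne0$ in $A^n$.
\end{description}

Let $E$ be the dual complex on $P$, with $(A^j)^*\otimes\mathcal O(-j)$ in degree $-j$. Its cohomology sheaf in degree $-j$ is supported on $Z_j$ and so has no $H^j$. Hence $\mathbb H^0(P,E)=0$.

If the product vanishes, then $\Lambda X_K\to A$ vanishes in degrees $\ge n$. Dually $E$ maps to the part $E'$ of the Koszul complex with terms $\Lambda^jX_K^*\otimes\mathcal O(-j)$, $j<n$. The map is the identity in degree $0$. The sheaves $\mathcal O(-j)$ with $0<j<n$ have no cohomology. So the composition $H^0(\mathcal O)\to\mathbb H^0(E)\to\mathbb H^0(E')$ is an isomorphism, a contradiction.

\medskip
The coefficients of $x_1\cdots x_n$ are the maximal minors of the matrix $(fx_i)$, as homogeneous polynomials in $f$. By Claim 3 one of them has a monomial with all exponents less than $p$. It is therefore a non-zero function on $F$.
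\end{proof}

\section{Large spaces of linear maps}

\begin{theorem}\label{dense}
Let $F\times X\to Y$ be admissible and let $F_1\subseteq F$ be internal. Then the image of $F_1$ in $\Hom(X,Y)$ has dimension $\preceq\dim(X/\ann F_1)+\dim F_1X$.
\end{theorem}

\begin{proof}
For all but finitely many $\alpha\in K$, a finite Kronecker module with two maps $a,b$ satisfies
\begin{equation}\label{reg}
b\cdot\ker(a-\alpha b)\subseteq\im(a-\alpha b).
\end{equation}
Indeed, this holds wherever $a-\alpha b$ has its generic rank. By Lemma \ref{baur} there is an $\alpha$ such that \eqref{reg} holds for all pairs of maps $X\to Y^{64}$ and $X^{64}\to Y$ with entries in $F$. Let $L$ be the degree of $\alpha$.

This property is preserved by transposition, by shrinking $F$, and by replacing $Y$ with $FX$. By transfer it suffices to show $\dim F\le C_L(\dim X+\dim Y)$ for a finite space $F$ of maps with this property.

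\begin{description}
\item[Claim] If $n=\dim X\le\dim Y$, there is $F''\subseteq F$ of codimension at most $(4L^3+1)\dim Y$ with $\dim F''X\le n/3$.
\end{description}

The claim or its transpose reduces $\dim X+\dim Y$ by the factor $2/3$. Iteration until one of the spaces is zero gives the theorem.

Let $\eps=1/(4L^3)$ and $\rho(F')=\max_x\dim F'x$. Choose $F'$ such that $\rho(F')+\eps\codim F'$ is minimal, and put $\rho=\rho(F')$. Then $\codim F'\le4L^3\dim Y$. Choose $x_1,\dots,x_L$ successively, each of maximal rank on the annihilator of the earlier ones in $F'$. These ranks are at least $\rho-\eps L\rho$. So $F'\to\bigoplus F'x_i$ has rank at least $L\rho-\eps L^2\rho$. Since $x_1+\dots+x_L$ has rank at most $\rho$, the space $P=\sum F'x_i$ has dimension at most $\rho+\eps L^2\rho$.

Let $x=\sum\alpha^{i-1}x_i$. Its $L$ Galois conjugates span the same $K$-space as the $x_i$. Let $G\subseteq F'_K$ be the annihilator of the conjugates under the $L-1$ non-trivial automorphisms. Then
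\[\dim Gx\ge L\rho-\eps L^2\rho-(L-1)\dim P\ge\tfrac34\rho .\]
Let $S=\{(a,b)\in F'\times F':(a-\alpha b)x=0\}$. The space $S_K$ is defined by the conjugates of this equation, so it contains $(\alpha g,g)$ for $g\in G$. Hence for every $x'\in X_K$ the linear map $(a,b)\mapsto(a-\alpha b)x'-bx$ has rank at least $\frac34\rho$ on $S_K$.

Suppose $24\rho>2n$, and put $E=S^{32}$. The pairs $(e,x')\in E_K\times X_K$ with $(a_i-\alpha b_i)x'=b_ix$ for all $i\le32$ form a variety of dimension at most $\dim E-n-1$. It lies in the zero set of $2n+1$ generic combinations of these quadrics, and this set satisfies the same bound. By B\'ezout's inequality \cite{Hei83} its projection to $E_K$ has at most $2^{2n+1}q^{\dim E-n-1}$ points over $\F_q$. For $q=p^2$ this is less than $q^{\dim E}$.

A point outside the projection has two coordinates in $E$. They give $64$ pairs in $S$ without a common solution $x'$, in contradiction to \eqref{reg}. Hence $\rho\le n/12$. The claim follows from Lemma \ref{fl}, applied to $X$ as a space of maps $F'\to Y$.
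\end{proof}

\begin{lemma}\label{clos}
Let $F\times X\to Y$ be admissible, $F_1\subseteq F$ internal, and $r=\dim(X/\ann F_1)$. There is $f\in F_1$ such that $F_1\cap\ann(\ker f)$ has codimension $\preceq r$ in $F_1$.
\end{lemma}

\begin{proof}
A random $f\in F_1$ kills $x$ with probability $p^{-\dim F_1x}$. So for some $f$ every $x\in\ker f$ has rank at most $r$ on $F_1$. By Lemma \ref{fl} there is $F_2\subseteq F_1$ of codimension at most $4r$ with $\dim(F_2\ker f)\le4r$. Apply Theorem \ref{dense} to $F_2$ and the admissible map $F\times\ker f\to Y$.
\end{proof}

\begin{lemma}\label{small}
For an admissible map $\dim(F/F^{\fin})\preceq\dim X$.
\end{lemma}

\begin{proof}
We assume $F^{\fin}=0$ and suppose $\dim X\ll N=\dim F$. By {\bf Chain}, among $F$ and the groups $\ann(\ker f)$ there is a minimal $F_1$ with $\delta(F_1)>0$. Let $F_1x\ne0$ and $F_2=F_1\cap x^\perp$. If $\delta(F_2)>0$, then Lemma \ref{clos} gives $f\in F_2$ with $\delta(\ann(\ker f))>0$. This group lies in $F_2$, which is impossible.

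We replace $F$ by $F_1$, $X$ by $X/\ann F_1$ and $Y$ by $F_1X$. Then $X$ is infinite and $\delta(x^\perp)=0$ for all $x\ne0$. Moreover $\dim Y\preceq N$. This follows from {\bf Width} if $Y$ is definable, and from Theorem \ref{dense} for $Y^*\times F\to X^*$ otherwise.

For $\bar x\in X^k$ let $M(\bar x)$ be the Kronecker module given by the maps $x_i:F\to Y$. Let $R$ be the kernel of the induced map $F^k\to Y$. Lemma \ref{clos} for $F^k\times X^k\to Y$ gives a subgroup $R'\subseteq R$ from a fixed definable family with $\delta(R/R')=0$. We apply Lemma \ref{baur} to the Kronecker module with spaces $F$ and $F^k/R'$, and add the simple summands that come from $Y/\sum Fx_i$. We obtain a finite list $\mathcal B_k$ of indecomposable modules, independent of $\bar x$, and reals $\mu_B\ge0$ such that
\[\delta\Hom(E,M(\bar x))=\sum_{B\in\mathcal B_k}\mu_B\dim\Hom(E,B)\quad\text{for all finite }E.\]
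The functions $\dim\Hom(-,B)$ of different indecomposable modules are linearly independent \cite{Aus82}. So the weights $w_{\bar x}(B)=\mu_Bd_B$ are well defined and compatible with passing to tuples in the span of $\bar x$.

\begin{description}
\item[Claim] Let $\eta>0$. For large $k$ and linearly independent $\bar x\in X^k$, every $B$ with non-zero $F$-part has weight at most $\eta$.
\end{description}

Otherwise an indecomposable summand $C$ of $B\otimes K$ has dimension at most some $T=T(\eta)$. Every non-zero $x$ in the span of $\bar x$ is injective on $C$. Choose a tuple $\bar x_0$ of $T^2$ elements of this span whose $K$-span contains the actions of all $x_i$ on $C$. The restrictions of $C$ to $(\bar x_0,x)$ have their summands in a finite list that depends only on $T$. For large $k$ the restrictions for two elements $x\ne x'$ are isomorphic. An isomorphism commutes with $\bar x_0$, hence with $x$. So $x-x'$ vanishes on $C$, a contradiction.

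\medskip
Fix such a $k$. Let $B_0$ be the sum of all $B$ that have positive weight for some independent $\bar x$. Choose a simple $\End(B_0)$-submodule of its $F$-part, generated by $z\in B$. Let $D_{\bar x}\subseteq F$ be the set of images of $z$ under the homomorphisms $B\to M(\bar x)$. Then $\delta(D_{\bar x})=w_{\bar x}(B)$. Let $D$ be the union of the $D_{\bar x}$ for independent $\bar x$. Since $\delta(X)=0$, we have $0<\delta(D)\le\eta$.

The set $D$ is definable over the parameters of the map. This is clear if $X$ is definable. Let $X=W^*$. The equations for a homomorphism, with given values in $F$, say that $\bar x\in(W^k)^*$ vanishes on a definable subgroup. Independence says that $(x_i(w_j))$ is the identity matrix for some $w_1,\dots,w_k\in W$. The existence of a functional with these properties is a first order condition.

As $\eta$ is arbitrary, we get infinitely many such sets $D$. This contradicts {\bf Types}.
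\end{proof}

\begin{theorem}\label{rank}
Let $V\times U\to W$ be admissible with $U$ definable. There is a standard $C$ such that for all internal $V_1\subseteq V$
\[\dim V_1/(V_1\cap V^{\fin})\le C\max_{v\in V_1}\dim vU .\]
\end{theorem}

\begin{proof}
Let $r$ be the maximum. By overspill it is enough to prove the inequality with $\preceq$ for each $V_1$. By Lemma \ref{fl} we have $V_1U_0\subseteq W_0$ with $\codim U_0+\dim W_0\le4r$. A union bound over $U/U_0$ gives $v\in V_1$ such that all elements of $U_1=\ker v$ have rank at most $8r$ on $V_1$. By Lemma \ref{fl} there is $V_2\subseteq V_1$ of codimension $\preceq r$ with $\dim V_2U_1\preceq r$.

Apply Lemma \ref{clos} to the transpose of $V\times U_1\to W$. It gives $f\in V_2$ such that the definable group $V_3=\{v':v'U_1\subseteq fU_1\}$ meets $V_2$ in codimension $\preceq r$. By Lemma \ref{small} for the transpose of $V_3\times U_1\to fU_1$, the elements of finite rank on $U_1$ form a subgroup $V_4$ of codimension $\preceq r$ in $V_3$.

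By Lemma \ref{fin}, $V_4U_2\subseteq W_2$ with $W_2$ finite and $U_2$ definable of finite index in $U_1$. Finally apply Lemma \ref{small} to $V_4\times U/U_2\to W/W_2$. It shows $\dim V_4/(V_4\cap V^{\fin})\preceq r$.
\end{proof}

\section{Removing zero divisors}

In this section we suppose that there is a definable bilinear map $U\times V\to W$ with $V/V^{\fin}$ infinite.

\begin{lemma}\label{minrank}
The map and an infinite $N$ can be chosen such that $\delta(U)$, $\delta(V)$, $\delta(W)$ are positive and finite, and such that for a standard $c>0$ every non-zero $v\in V$ has rank at least $cN$.
\end{lemma}

\begin{proof}
By Lemma \ref{fin} we may assume $U^{\fin}=0$, $V^{\fin}=0$ and $W=UV$. Put $N=\dim V$. By Theorem \ref{rank} and {\bf Width} the three dimensions are comparable. Furthermore $\dim V'\le C(\codim U'+\dim W')$ whenever $U'V'\subseteq W'$. Let $t=\lceil16C\rceil$.

\begin{description}
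\item[Claim] If $U'$ is internal with $\delta(U/U')=0$, there is a $t$-tuple in $U'$ whose common kernel $H$ satisfies $\delta(H)=\delta(U/\ann H)=0$.
\end{description}

Choose $U''\subseteq U'$, $V'$, $W'$ with $U''V'\subseteq W'$ such that $\dim V'-2Ce$ is maximal, where $e=\dim U'/U''+\dim W'$. Then $2Ce\le\dim V'\le C(e+\codim U')$. So $e$ and $\dim V'$ are $\ll N$. By maximality, $U''\times V/V'\to W/W'$ satisfies the assumption of Theorem \ref{sep} with the constant $2C$. We get a $t$-tuple in $U''$ with kernel $H\subseteq V'$. Theorem \ref{dense} for $U\times H\to W$ and $U''$ gives $\delta(U/\ann H)=0$.

\medskip
By {\bf Chain} there is a maximal kernel $H$ of a $t$-tuple with $\delta(H)=\delta(U/\ann H)=0$. If $v$ has rank $\ll N$, the claim for $U'=\ann H\cap v^\perp$ shows $v\in H$. By overspill the map $\ann H\times V/H\to W$ is as required.
\end{proof}

We fix such a map. A $b\times a$ matrix over $U$ defines a map $V^a\to W^b$. A random row kills a given non-zero element of $V^a$ with probability at most $p^{-cN}$. Hence:

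\begin{description}
\item[Row] Every internal set of fewer than $p^{scN}$ non-zero elements of $V^a$ is disjoint from the kernel of some $s\times a$ matrix.
\end{description}

For internal $H\subseteq V$ let $\theta(H)$ be the infimum of $b/a$ over all $b\times a$ matrices that are injective on $H^a$. Using block diagonal matrices and {\bf Row} we obtain
\begin{equation}\label{lip}
\theta(H')\le\theta(H)\le\theta(H')+\delta(H/H')/c\qquad\text{for }H'\subseteq H .
\end{equation}
So $\theta=\theta(V)$ is finite, and $\theta\ge\delta(V)/\delta(W)>0$. For definable $H$ the number $\theta(H)$ depends only on the type of the parameters.

\begin{lemma}\label{gap}
There are definable $U_0\subseteq U$ and $V'\subseteq V$, a finite $W_0\supseteq U_0V'$, and integers $a,b$ with $(b+2)/a<\theta(V')$, such that for every $u\notin U_0$ some $b\times a$ matrix is injective on $(V'\cap u^\perp)^a$.
\end{lemma}

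\begin{proof}
For rational $\lambda>0$ let $\kappa_\lambda(H)$ be the infimum of $\delta(H^a\cap\ker L)/a$ over all $b\times a$ matrices $L$ with $b/a=\lambda$. It is zero for $\lambda>\theta(H)$. By {\bf Row} it is at least $c(\theta(H)-\lambda)$. Deleting rows from an injective matrix shows $\kappa_\lambda(H)\le\delta(W)(\theta-\lambda)$ for $\lambda<\theta$. Moreover
\[\kappa_\lambda(H_1)+\kappa_\lambda(H_2)\le\kappa_\lambda(H_1+H_2)+\kappa_\lambda(H_1\cap H_2).\]

To see this, take matrices $L_1,L_2$ of the same size that are nearly optimal for $H_1+H_2$ and $H_1\cap H_2$ respectively. Consider the pencil $L_1+zL_2$ on either of these two spaces. Its generic rank is at least the ranks of $L_1$ and $L_2$. The drops in rank at the points $z\in\F_q$ sum to at most $a\dim V$. So for large $q$ some $z$ is nearly optimal for both spaces. Restriction of scalars turns $L_1+zL_2$ into a matrix over $U$ with the same ratio. For a single matrix the inequality is clear.

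Let $d(H)$ be the limit of $\kappa_\lambda(H)/(\theta-\lambda)$ along a fixed ultrafilter with $\lambda\uparrow\theta$. It is zero if $\theta(H)<\theta$, and it lies in $[c,\delta(W)]$ otherwise. Choose a definable $H$ with $\theta(H)=\theta$ such that $d(H)$ is less than twice the infimum over such groups. By the inequality above, the definable $H'\subseteq H$ with $\theta(H')=\theta$ are closed under intersections. Hence
\[U_0=\{u:\theta(H\cap u^\perp)=\theta\}\]
is a subgroup, and $\theta(H\cap\ann\Phi)=\theta$ for all finite $\Phi\subseteq U_0$. By {\bf Types}, $U_0$ is definable.

Let $H_0$ be the group of elements of $H$ with finite rank on $U_0$. Given $\Phi$ and $\eps>0$, enlarge $\Phi$ until every $u\in U_0$ has rank at most $\eps N$ on $H\cap\ann\Phi$. By Lemma \ref{fl}, this group has a subspace of codimension at most $4\eps N$ whose elements have rank at most $4\eps N$ on $U_0$. By Theorem \ref{rank} and \eqref{lip} we get $\theta(H_0\cap\ann\Phi)\ge\theta-O(\eps)$. So $\theta(H_0\cap\ann\Phi)=\theta$ for every finite $\Phi\subseteq U_0$.

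By Lemma \ref{fin} a subgroup of finite index in $U_0$ maps $H_0$ into a finite $W_0$. Let $\Phi$ be a set of coset representatives and $V'=H_0\cap\ann\Phi$. The numbers $\theta(V'\cap u^\perp)$ for $u\notin U_0$ are finitely many and less than $\theta=\theta(V')$. The integers $a,b$ exist by {\bf Types}, after passing to a common block diagonal multiple and adding zero rows.
\end{proof}

\begin{lemma}\label{set}
Let $F\times X\to Y$ be an internal bilinear map with $\dim X\preceq N$. Let $\mathcal X\ne\emptyset$ be an internal set of elements of $X$ of rank $\ll N$. Then the span of $\mathcal X$ contains an internal subspace $X'$ with $\delta(X')\ge\delta(\mathcal X)$ all of whose elements have rank $\ll N$.
\end{lemma}

\begin{proof}
Let $r\ge2$ bound the ranks in $\mathcal X$, with $r\ll s\ll N$. Choose a subspace $X_1$ of the span for which $\log_p|\mathcal X\cap X_1|-(2r/s)\dim X_1$ is maximal. Then $\delta(X_1)\ge\delta(\mathcal X)$.

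Suppose that for every $x\in\mathcal X\cap X_1$ at least half of the elements of $x^\perp$ have rank greater than $s$ on $X_1$. By double counting, one such element $f$ kills a fraction at least $p^{-r-1}$ of $\mathcal X\cap X_1$. Then $X_1\cap\ker f$ has a larger value, a contradiction.

So for some $x$ more than half of $x^\perp$ has rank at most $s$ on $X_1$. Then all of $x^\perp$ has rank at most $2s$ there. Lemma \ref{fl} gives $X'\subseteq X_1$ of codimension at most $8s$ whose elements have rank at most $r+8s$.
\end{proof}

\begin{theorem}\label{nzd}
There is a definable bilinear map on two infinite spaces without zero divisors.
\end{theorem}

\begin{proof}
Put $X=U/U_0$ and $\bar W=W/W_0$. Ranks now refer to the map $X\times V'\to\bar W$. By Lemma \ref{minrank}, $\delta(X)>0$. By Lemma \ref{gap} and \eqref{lip}, every non-zero element of $X$ has rank at least $c'N$ for a standard $c'>0$.

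\begin{description}
\item[Claim 1] For every $m>0$ there is $\eta>0$ with the following property. For every internal $X_1\subseteq X$ with $\delta(X_1)\ge m$ there is an infinite definable $S\subseteq V'^a$ whose non-zero elements have rank greater than $\eta N$ on $X_1$.
\end{description}

The group $S$ will be the kernel of a $(b+1)\times a$ matrix. Every such kernel is infinite, since otherwise one more row would give an injective matrix. By overspill it suffices to find the matrix for infinitesimal $\eta$.

By saturation there is an internal subspace $V_1\subseteq V'$ of maximal coarse dimension whose elements have rank $\ll N$ on $X_1$. By Lemma \ref{fl} some $u\notin U_0$ has rank $\ll N$ on $V_1$. Let $L$ be a $b\times a$ matrix that is injective on $(V'\cap u^\perp)^a$. Then $\delta(V_1^a\cap\ker L)=0$.

Let $\mathcal Y$ be the set of elements of $V'^a\cap\ker L$ of rank at most $\eta N$ on $X_1$, and let $\mathcal Y_i$ be its $i$-th projection. By Lemma \ref{set} we have $\delta(\mathcal Y_i+V_1)=\delta(V_1)$. Hence $\delta(\mathcal Y)=0$. By {\bf Row} one more row removes the non-zero elements of $\mathcal Y$.

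\medskip
For internal $F\subseteq X$ let $\sigma(F)$ be the supremum of $\delta(X')/\delta(P)$. Here $0\ne X'\subseteq F$ and $P\subseteq\bar W$ are internal, and all elements of $X'$ have rank $\ll N$ modulo $P$. We put $\sigma(0)=0$. Since $\delta(P)\ge c'$, the number $\sigma=\sigma(X)$ is finite. It is positive.

\begin{description}
\item[Claim 2] Let $H\subseteq X$ be definable and $0<\lambda<\sigma(H)$. Let $\mathcal F$ be an internal family of subspaces of $H$ with $\delta(\mathcal F)<\infty$ and $\sigma(F)\le\lambda$ for $F\in\mathcal F$. Then for some $k$ there is an infinite definable subgroup of $H^k$ that meets every $F^k$ in $0$.
\end{description}

By Lemma \ref{fl} there are $\eps>0$, $X'\subseteq H$ and $V''\subseteq V'$ with $\delta(V'/V'')=0$ and $\delta(X')>(\lambda+3\eps)\delta(X'V'')$. Let $L$ be a random $l\times k$ matrix over $V''$, where $l=\lceil(\lambda+2\eps)k\rceil$ and $k$ is large. Its kernel on $H^k$ is definable. It is infinite by comparison of dimensions on $X'^k$.

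By Lemma \ref{set} and overspill there is $\eta'>0$ with the following property. If $F\in\mathcal F$ and $\dim P\ge c'N/2$, then at most $p^{(\lambda+\eps)\dim P}$ elements $x\in F$ satisfy $\dim(xV''+P)/P\le\eta'N$.

Given $0\ne\bar x\in F^k$, choose greedily $O(1/\eta')$ of its coordinates, the first one non-zero, such that the sum $P$ of their images satisfies this inequality for all coordinates. The number of pairs $(F,P)$ is at most $p^{C'N}$, where $C'$ does not depend on $k$. The probability of $L\bar x=0$ is at most $p^{-l\dim P}$. So the expected number of such $\bar x$ in the kernel is at most $p^{C'N-\eps kc'N/2}$. For large $k$ this is less than $1$.

\medskip
For $\eps\le\sigma/2$ let $m(\eps)$ be the infimum of $\delta(H)$ over the definable $H\subseteq X$ with $\sigma(H)>\sigma-\eps$. It is at least $m=\sigma c'/2$. Take $\eta$ from Claim 1. The function $m(\eps)$ is monotone and bounded. So there are $\eps<\sigma/4$ and a definable $H$ with $\sigma(H)>\sigma-\eps$ and $\delta(H)<m(2\eps)+\eta$.

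Take $S$ from Claim 1 for $X_1=H$. For $0\ne s\in S$ we have $\delta(H\cap s^\perp)<m(2\eps)$. Hence $\sigma(H\cap s^\perp)\le\sigma-2\eps$. Claim 2 for these subspaces gives an infinite definable $S'\subseteq H^k$. The map $S'\times S\to\bar W^{k\times a}$ of all products of coordinates has no zero divisors.
\end{proof}

\section{Bilinear maps without zero divisors}

Let $U\times V\to W=UV$ be definable and without zero divisors, with $U$ and $V$ infinite. Put $N=\dim V$. By Theorem \ref{rank} and {\bf Width}, the numbers $\delta(U)$, $\delta(V)$, $\delta(W)$ are positive and finite. First we show that few parameters define very small subgroups.

\begin{lemma}\label{grow}
Let $n$ be large and $\eps=2^{-n^{1/5}}$. Every infinite subspace of $U$ contains a linearly independent $n$-tuple over which a chain of subgroups $0=V_0\subseteq\dots\subseteq V_l\subseteq V$ is definable, with $\delta(V_l)\ge\delta(V)/2$ and $\delta(V_{i+1}/V_i)\le\eps$. The same holds with $U$ and $V$ exchanged.
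\end{lemma}

\begin{proof}
Fix an integer $y\ge2\delta(W)/\delta(V)$. For a Kronecker module $B$ let $B^+$ be the largest submodule $Z$ for which $y\dim Z_V-\dim Z_W$ is maximal. This quantity is non-negative on all quotients of $B^+$. The construction is preserved by homomorphisms and commutes with direct sums and with extension of scalars. The $V$-part of $M(\bar a)^+$ has coarse dimension at least $\delta(V)/2$. By the remarks after Lemma \ref{baur}, it suffices to find $\bar a$ such that all blocks with $B^+\ne0$ have weight at most $\eps$.

Implied constants depend only on $p$ and the three coarse dimensions. Let $R=\log((\delta(V)+\delta(W))/\eps)$, and let $m$ be a large constant times $R^2$. Thus $m^2=O(n^{4/5})$.

For a tuple $\bar u$ of length at most $m$, let $w(\tau)=w_{\bar u}(\tau)$ be the weight in $M(\bar u)$ of an indecomposable module $\tau$ over $K$. The \emph{colour} of $\bar u$ is the function $\tau\mapsto\lfloor100w(\tau)/\eps\rfloor$. By Lemma \ref{baur} there are finitely many colours. By the theorem of Graham, Leeb and Rothschild \cite{GLR72}, the given subspace contains an $n$-dimensional $A$ whose $m$-dimensional subspaces all realize the same set of colours. So the tuples from $A$ of a given length $\le m$ have at most $p^{m^2}$ colours. Let $\bar a$ be a basis of $A$.

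Suppose that $C$ is an indecomposable summand of $M(\bar a)\otimes K$ with $w(C)>\eps$ and $Z=C^+\ne0$. Then $\log\dim C\le R$ and $Z_W=AZ_V$. We write $C_{\bar u}$ for the restriction to a tuple $\bar u$ from $A$. Let $\rho$ belong to $\bar u$, and let $\pi$ range over representatives of the Galois orbits for a longer tuple. Then
\begin{equation}\label{wt}
w(\rho)=\sum_\pi w(\pi)\cdot\#\{\text{summands of }\pi_{\bar u}\text{ that are conjugate to }\rho\}.
\end{equation}
In the same way all summands of all $C_{\bar u}$ have weight greater than $\eps$.

We build a random tuple in $m/2$ steps. Given $\bar u$, choose $u\in A$ uniformly. Then choose $u'$ uniformly such that $(\bar u,u')$ has the colour of $(\bar u,u)$. Append $u,u'$ to $\bar u$.

\begin{description}
\item[Claim 1] After $O(R)$ steps $Z_W=\sum_iu_iZ_V$ with probability at least $0.99$.
\end{description}

Let $Q$ be the quotient of $Z_W$ by the current sum, and let $r$ be the average rank of $u:Z_V\to Q$. Lemma \ref{fl} gives a quotient of $Z$ with dimensions $(e,\dim Q-e')$, where $e+e'\le4r$. Hence $\dim Q\le4yr$. So each step multiplies the expected dimension of $Q$ by at most $1-1/(4y)$.

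\medskip
Let $g=\dim\Hom(Z_{\bar u},C_{\bar u})\ge1$. Give each summand $\rho$ in a decomposition of $C_{\bar u}$ the mass $\dim\Hom(Z_{\bar u},\rho)/g$. Decompose $C_{\bar u,u,u'}$ into summands $\pi$, and each $\pi_{\bar u}$ into summands $\rho$. Call such a summand $\rho$ \emph{stable} if $w(\pi)>\frac23w(\rho)$. Let $\beta$ be the mass of the unstable summands. Let $1-\ell$ be the factor by which $g$ decreases in this step.

\begin{description}
\item[Claim 2] There is a step after those of Claim 1 at which the expectation of $\beta+\ell$ is at most $10^{-3}$.
\end{description}

Let $\Phi\in[0,R]$ be the mean of $\log(w(\rho)/\eps)$ with respect to the masses. We have $\Hom(Z_{\bar u,u,u'},\pi)\subseteq\Hom(Z_{\bar u},\pi_{\bar u})$. So the next value satisfies $(1-\ell)\Phi'\le\Phi-\beta\log\frac32$, and hence $\Phi'\le\Phi-\beta\log\frac32+\ell R$. The sum of all $\ell$ is at most $2R$. So the sum of all $\beta+\ell$ is $O(R^2)$, and the choice of $m$ gives the claim.

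\medskip
At this step choose $u''$ uniformly such that $(\bar u,u'')$ and $(\bar u,u,u'')$ have the colours of $(\bar u,u')$ and $(\bar u,u,u')$. Then $(\bar u,u,u'')$ has the same distribution as $(\bar u,u,u')$. With probability at least $0.98$ there are at least $10^{-4}p^{n-2m^2}$ choices for $u''$. So we can fix an outcome in which $u'\ne u''$, the conclusion of Claim 1 holds, and $\beta,\ell\le0.1$ for both $u'$ and $u''$.

\begin{description}
\item[Claim 3] $C_{\bar u,u'}$ and $C_{\bar u,u''}$ have a common direct summand $C'$ such that $\dim\Hom(Z_{\bar u},C'_{\bar u})\ge0.8g$.
\end{description}

Fix an isomorphism type $\rho$ in $C_{\bar u}$. For a fixed longer tuple, call an indecomposable module \emph{dominant} if its restriction contains $\rho$ and its weight exceeds $w(\rho)/2$. By \eqref{wt} all dominant modules are conjugate, and each contains exactly one summand conjugate to $\rho$. A module of weight greater than $\frac23w(\rho)$ that contains $\rho$ is dominant for every tuple of the same colour that extends $\bar u$.

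Let $\rho$ be stable in $\pi$. Let $\tau$ and $\tau'$ be the summands containing $\rho$ in the restrictions of $\pi$ to $(\bar u,u)$ and $(\bar u,u')$. Both are dominant for $(\bar u,u)$, so they are conjugate. Any other $\pi$ in which $\rho$ is stable, for $u'$ or for $u''$, is a conjugate of this one by an automorphism that fixes $\rho$. The Galois group is abelian, so this automorphism fixes $\tau$ if and only if it fixes $\tau'$. Hence $\tau'=f(\tau)$ for a single injective function $f$, the same for $u'$ and $u''$.

Let $n(\tau)$ be the multiplicity of $\tau$ in $C_{\bar u,u}$. Let $s'(\tau)$ and $s''(\tau)$ count the stable copies of $\rho$ that give $\tau$ for $u'$ and $u''$ respectively. Both are at most $n(\tau)$. The largest common summand $C'$ contains $f(\tau)$ at least $\min(s',s'')\ge s'+s''-n$ times. We sum over $\tau$. The multiplicity of $\rho$ in $C'_{\bar u}$ is then at least its multiplicity in $C_{\bar u}$ minus the numbers of unstable copies for $u'$ and for $u''$. The claim follows.

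\medskip
The space $\Hom(Z_{\bar u,u'},C_{\bar u,u'})$ has codimension at most $0.1g$ in $\Hom(Z_{\bar u},C_{\bar u})$. The same bound on the codimension holds for the summand $C'$. By Claim 3, $\Hom(Z_{\bar u,u'},C_{\bar u,u''})$ has dimension at least $0.7g$. So these two subspaces of $\Hom(Z_{\bar u},C_{\bar u})$ share some $h\ne0$.

For $z\in Z_V$ we have $u'h(z)=h(u'z)=u''h(z)$. Since $u'-u''$ is injective, $h$ vanishes on $Z_V$. By Claim 1 it vanishes on $Z_W$ as well, a contradiction.
\end{proof}

\begin{theorem}\label{code}
Every definable bilinear map on two infinite spaces has zero divisors.
\end{theorem}

\begin{proof}
Suppose not, and keep the notation above. Let $G_i=U$ for even $i$ and $G_i=V$ for odd $i$. Put $\sigma_i=2^{-2i^2}$ and fix a large $i_0$. By Lemma \ref{grow} we find, for $i\ge i_0$, definable subgroups $S_i\subseteq G_i$ and independent $2^i$-tuples $a_i$ in $S_i$ such that $\sigma_i\le\delta(S_i)\le2\sigma_i$ and $S_{i+1}$ is definable over $a_i$. We name the parameters of $S_{i_0}$.

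Let $h=\lfloor\delta(G_{i+1})/3\sigma_i\rfloor$. By a union bound, some $h$-tuple in $G_{i+1}$ defines an injection $S_i^h\to W$. This is a first order property. So every conjugate of $S_i$ has dimension at most $C\sigma_iN$, where $C$ does not depend on $i$ or $i_0$.

Fix $L>i_0+2$. We choose $2^i$-tuples $e_i$ in $S_i$, for $i=L$ down to $i_0$, such that the map
\[\bigoplus_{i_0\le i\le L-2}S_{i+1}^{2^i}\to W,\qquad(\pi_i)\mapsto\sum_ie_i\cdot\pi_i\]
is injective. A random choice works at each step. Indeed $e_i\cdot\pi_i$ takes a given value with probability at most $1/|S_i|$ if $\pi_i\ne0$, and $\sum_{l\ge i}2^{l+1}\sigma_{l+1}<\sigma_i$.

Put $c_i=(a_i,e_i)$ and $c=(c_{i_0},\dots,c_L)$. Arrange $c_{i+2}$ as an $8\times2^i$ matrix over $G_i$. Let
\[H(c)=\Big\{\sum_{i_0\le i\le L-2}(e_i\cdot\pi_i,\ c_{i+2}\,\pi_i):\pi_i\in S_{i+1}^{2^i}\Big\}\subseteq W\times W^8 .\]

Let $c'$ have the type of $c$ over $c_{i_0},c_{i_0+1}$, and let $j$ be the first index with $c_j'\ne c_j$. For given $j$ there are at most $p^{C'2^j\sigma_jN}$ such tuples $c'$. The terms with $i\ge j-1$ contribute at most $C'2^j\sigma_jN$ to the dimension of $H(c')$. Here $C'$ depends only on $C$.

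The terms with $i\le j-2$ give, for $c$ and for $c'$, the graphs of two linear maps on the same domain. Choose a column in which $c_j$ and $c_j'$ differ. The corresponding copy of $S_{j-1}$ in $H(c)$ meets the graph for $c'$ in $0$, because there are no zero divisors. Hence $H(c)\cap H(c')$ has codimension at least $\dim S_{j-1}-C'2^j\sigma_jN$ in $H(c)$.

We have $\sigma_{j-1}/\sigma_j=2^{4j-2}$. So for large $i_0$ these intersections do not cover $H(c)$. Let $d\in H(c)$ lie in none of them. The type of $c$ is isolated, so $c$ is definable over $d,c_{i_0},c_{i_0+1}$. The length of this tuple does not depend on $L$, whereas $c$ has at least $2^L$ different entries. This contradicts {\bf Types}.
\end{proof}

\begin{theorem}\label{tri}
Let $U\times V\to W$ be a definable bilinear map, or let it be given by a definable trilinear form on $U\times V\times Z$ with $W=Z^*$. Then there are definable subgroups $U'$ and $V'$ of finite index such that $U'V'$ is finite.
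\end{theorem}

\begin{proof}
In the first case $V/V^{\fin}$ is finite by Theorems \ref{nzd} and \ref{code}, and Lemma \ref{fin} applies.

In the second case consider $Z\times U\to V^*$. By Lemma \ref{fin} we may assume $Z^{\fin}=0$, after passing to subgroups of finite index in $U$ and $V$. By Theorem \ref{rank} the map $U\times Z\to V^*$ satisfies the assumption of Theorem \ref{sep} with a standard constant. So there are $a_1,\dots,a_t\in U$ without a common kernel in $Z$. Dually $Z^*=a_1V+\dots+a_tV$. This identifies $Z^*$ with a definable quotient of $V^t$, and we are in the first case.
\end{proof}

\section{Multilinear structures}

\begin{definition}
A \emph{monomial} is a product of linear and bilinear forms in disjoint sets of variables. In the vector-valued case it is multiplied by a constant vector or by a linear map of one further variable. Every variable occurs exactly once.
\end{definition}

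The \emph{partition rank} of a multilinear form is the least number of terms in a representation as a sum of products of two multilinear forms in complementary non-empty sets of variables. A \emph{slice} is obtained by fixing at least one variable.

\begin{fact}[\cite{BL15,Jan20,Mil19}]\label{inv}
For all $d$ and $\eps>0$ there is $r$ with the following property. Let $T$ be a $d$-linear form on finite $\F_p$-spaces. If $T(u_1,\dots,u_{d-1},\cdot)$ is zero with probability at least $\eps$, then $T$ has partition rank at most $r$.
\end{fact}

The next lemma uses the derivative argument of J.~Draisma \cite{Dra19}.

\begin{lemma}\label{slice}
A $d$-linear form $T$ of finite partition rank, $d\ge2$, is a finite linear combination of products of at least two slices of $T$ in disjoint non-empty sets of variables.
\end{lemma}

\begin{proof}
For large $k$, the arrays $(T(a_{1,i_1},\dots,a_{d,i_d}))_{i_1,\dots,i_d\le k}$ with vectors $a_{j,i}$ over $K$ are not Zariski dense, since they depend on $O(k^{d-1})$ parameters. Let $f\ne0$ be a polynomial of minimal degree that vanishes on them. It is not a $p$-th power. So some partial derivative, say that for the entry $(1,\dots,1)$, has a value $\gamma\ne0$ at one of the arrays.

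Replace $a_{j,1}$ by $a_{j,1}+t_ju_j$ and take the coefficient of $t_1\cdots t_d$. We find that $\gamma T(u_1,\dots,u_d)$ is a $K$-linear combination of products of slices. Apply an $\F_p$-linear map $K\to\F_p$ that sends $\gamma$ to $1$.
\end{proof}

\begin{theorem}\label{decomp}
In an $\omega$-categorical pseudofinite structure, every definable multilinear form or map of $\F_p$-spaces is a finite sum of monomials with definable factors.
\end{theorem}

\begin{proof}
We work in $\M$ and use induction on the arity $d$. Let $T$ be a form with $d\ge3$. Fixing $d-3$ variables gives trilinear forms to which Theorem \ref{tri} applies. By overspill, the indices and the orders in that theorem are bounded for this family. So the probability in Fact \ref{inv} is not infinitesimal. Lemma \ref{slice} and the induction finish this case.

Now let $T:V_1\times\dots\times V_d\to W$ with $d\ge2$. By the same argument the form $\lambda(T(\bar u))$, with $\lambda\in W^*$, has finite partition rank. In each product of Lemma \ref{slice}, the factor that contains $\lambda$ comes from a definable $W$-valued slice of $T$. By induction
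\[T(\bar u)=\sum_jf_j(\bar u)\,w_j+\sum_{i,l}f_{il}\big((u_s)_{s\ne i}\big)\,h_{il}(u_i),\]
with constants $w_j$, definable linear maps $h_{il}$, and internal multilinear forms $f_j$, $f_{il}$. It remains to make these forms definable.

Choose a definable $V_i'\subseteq V_i$ of finite index on which all linear combinations of the $h_{il}$ of finite rank vanish. Let $\pi_i:V_i\to V_i'$ be a projection; it is definable. The difference $T(\bar u)-T(\pi_1u_1,\dots,\pi_du_d)$ is a sum of products of definable linear forms with definable maps of smaller arity. So we may assume $V_i=V_i'$. After a change of bases the $w_j$ are independent, and for each $i$ every non-trivial combination of the $h_{il}$ has infinite rank.

Let $G$ be the definable set of all $\bar u$ for which the vectors $w_j$ and $h_{il}(u_i)$ are independent. Its complement has infinitesimal density. On $G$ all coefficients are definable functions. For every $\bar u$ there is $\bar v$ such that all tuples with $i$-th entry $v_i$ or $v_i+u_i$ lie in $G$. The value of a coefficient at $\bar u$ is an alternating sum of its values at such tuples. So the coefficients are definable, and the case of forms applies to them.
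\end{proof}

For the rest of this section $p$ is odd. Let $O$ be the countably infinite $\F_p$-space with a non-degenerate symmetric bilinear form $\langle\ ,\ \rangle$. It is unique up to isomorphism. Its theory is $\omega$-categorical, pseudofinite, decidable and supersimple of rank one \cite{CH03}.

\begin{definition}
Let $E_0$ and $E\ne0$ be finite spaces and $V=E_0\oplus(E\otimes O)$. The \emph{basic} data on $V$ are
\begin{enumerate}
\item the elements of $E_0$ and the linear forms that vanish on $E\otimes O$,
\item the linear maps $g_0\oplus(g\otimes\mathrm{id})$ with $g_0\in\End(E_0)$ and $g\in\End(E)$,
\item the bilinear forms $b_0\oplus(b\otimes\langle\ ,\ \rangle)$ with $b_0$ bilinear on $E_0$ and $b$ bilinear on $E$.
\end{enumerate}
A multilinear structure on $V$ is \emph{standard} if its operations and forms are finite sums of monomials with basic factors.
\end{definition}

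\begin{theorem}\label{class}
Let $p$ be odd. A countably infinite multilinear structure over $\F_p$ is $\omega$-categorical and pseudofinite if and only if it is isomorphic to a standard one.
\end{theorem}

\begin{proof}
A standard structure is interpretable in $O$, which gives one direction. For the other, let $\M=V$ be an ultraproduct of finite structures that is elementarily equivalent to the given one. By Theorem \ref{decomp} its operations are built from finitely many constants, definable linear forms $\varphi$, linear maps $g$ and bilinear forms $b$. We include the forms $\varphi\otimes\varphi$ among the $b$.

Consider $V\oplus V^*$ with the operators $g$, $g^*$, $x\mapsto b(x,\cdot)$ and $x\mapsto b(\cdot,x)$. Its internal endomorphism ring $\Lambda$ consists of the pairs $(f,f'^*)$ such that $f$ and $f'$ commute with all $g$ and satisfy
\[b(fx,y)=b(x,f'y),\qquad b(y,fx)=b(f'y,x)\]
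for all $b$. Exchanging $f$ and $f'$ is an involution of $\Lambda$. By Lemma \ref{baur} the primitive idempotents of $\Lambda$ have bounded rank.

We now argue as in \cite{QSS79}. On the semisimple quotient of $\Lambda$, the involution exchanges simple factors or acts on them as the adjoint for a non-degenerate hermitian, symmetric or alternating form. So in this quotient $1$ is a sum of orthogonal self-adjoint idempotents, each a sum of at most two primitive ones. They lift to $\Lambda$ one after the other: as $p$ is odd, there is a self-adjoint preimage, and a power of it is idempotent.

Hence $V$ is an internal direct sum of subspaces of bounded dimension that are invariant under all $g$ and pairwise orthogonal for all $b$. We collect isomorphic summands and obtain
\[V=E_0\oplus\bigoplus_{i\le s}E_i\otimes O_i .\]
Here the $E_i$ are finite and the $O_i$ are infinite internal spaces with non-degenerate symmetric forms. The maps $g$ and the forms $b$ have the basic shape.

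Each $\varphi$ vanishes on $E_i\otimes O_i$, since $\varphi\otimes\varphi$ has rank at most one. The components of the constants lie in $E_i\otimes O_i'$ for finite non-degenerate $O_i'\subseteq O_i$. We move these parts into $E_0$.

Finally take a countable elementary substructure of $V$ together with the $O_i$ and this decomposition. In it every $O_i$ is isomorphic to $O$. So it is standard with $E=\bigoplus E_i$. By $\omega$-categoricity it is isomorphic to the given structure.
\end{proof}

\begin{cor}
For odd $p$ there are only countably many countable $\omega$-categorical pseudofinite multilinear structures over $\F_p$, up to isomorphism. Their theories are decidable and supersimple of finite rank.
\end{cor}

Multilinear structures over $\F_{p^n}$ are included. We add the scalars as linear maps and replace each form by its coordinates.

\section{Groups and rings}

\begin{lemma}\label{add}
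Let $U\times V\to W$ be a biadditive map of abelian groups, definable in an $\omega$-categorical pseudofinite structure. Then there are definable subgroups $U'$, $V'$ of finite index such that $U'V'$ is finite.
\end{lemma}

\begin{proof}
We use induction on the exponent of $W$, which is finite. Let $p$ be a prime divisor of it. Theorem \ref{tri} for $U/pU\times V/pV\to W/pW$ gives subgroups of finite index whose products lie in $pW+W_0$ with $W_0$ finite. The group $(pW+W_0)/W_0$ has smaller exponent.
\end{proof}

\begin{cor}
Every $\omega$-categorical pseudofinite group has a definable normal subgroup of finite index with finite derived subgroup.
\end{cor}

\begin{proof}
By \cite[Proposition 1.2]{MT25} it is enough to consider $p$-groups $G$ of class at most two. Apply Lemma \ref{add} to the commutator map $G/Z(G)\times G/Z(G)\to Z(G)$ and take the preimage of $U'\cap V'$.
\end{proof}

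\begin{cor}
Every $\omega$-categorical pseudofinite associative ring $R$ has a definable ideal $I$ of finite index such that $I^2$ is finite.
\end{cor}

\begin{proof}
Let $I$ be the ideal of all $r$ for which $rR$ and $Rr$ are finite. Apply Lemma \ref{add} to the multiplication. Then $I$ contains $U'\cap V'$, so it has finite index. The group $I^2$ is generated by $U'V'$ and the finite sets $rR$ and $Rr$, where $r$ runs through representatives of $I/(U'\cap V')$. Hence it is finite.
\end{proof}

\end{document}
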